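\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Examples of W$^*$-superrigid abelian-by-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\newtheorem*{prop*}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\begin{abstract}
We prove that exactly two countable groups have group von Neumann algebra
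$L^\infty(\T^2)\rtimes\SL(2,\Z)$, and that $\Z^2\rtimes\G$ is
W$^*$-superrigid for every non-abelian free subgroup $\G$ of $\SL(2,\Z)$.
The proof rests on an orbit equivalence rigidity theorem for groups of
toral automorphisms, which needs neither higher rank nor property (T).
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and let $\G$ be a subgroup of $\GL(n,\Z)$. The group von Neumann
algebra $\LL(\Z^n\rtimes\G)$ is the crossed product of $L^\infty(\T^n)$ by
the dual action of $\G$. Recall that a countable group is
\emph{W$^*$-superrigid} if it is isomorphic to every countable group with
the same von Neumann algebra. The group $\G$ is \emph{strongly irreducible}
if no finite index subgroup preserves a proper non-zero subspace of $\R^n$.
It is \emph{proximal} if some element has a simple eigenvalue that is larger
in modulus than all the others. Both properties pass to the transposed group.
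They hold for all non-amenable subgroups of $\GL(2,\Z)$ and all Zariski dense
subgroups of $\SL(n,\Z)$ \cite{gm}. Our main result is as follows.

\begin{thmA}
Let $\G\le\GL(n,\Z)$ be strongly irreducible and proximal. Assume that $\G$
is weakly amenable and bi-exact, for instance a free group or any subgroup of
a hyperbolic group. If $G$ is a countable group and
$\LL(G)\cong\LL(\Z^n\rtimes\G)^t$ for some $t>0$, then $t=1$ and there is an
exact sequence
\[
1\to\Z^n\to G\to\G\to1
\]
inducing the given action of $\G$ on $\Z^n$. In particular, if $\G$ is free,
then $\Z^n\rtimes\G$ is W$^*$-superrigid.
\end{thmA}

\begin{cor*}
\begin{enumerate}
\item The group $\Z^2\rtimes\G$ is W$^*$-superrigid for every non-abelian
free subgroup $\G$ of $\SL(2,\Z)$.
\item Up to isomorphism, exactly two countable groups have von Neumann
algebra $L^\infty(\T^2)\rtimes\SL(2,\Z)$. They are the split and the
non-split extension of $\SL(2,\Z)$ by $\Z^2$.
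\item Let $\G\le\GL(n,\Z)$ and $\G'\le\GL(m,\Z)$ be as in Theorem A. Then
$\LL(\Z^n\rtimes\G)$ and $\LL(\Z^m\rtimes\G')$ are stably isomorphic if and
only if $m=n$ and $\G,\G'$ are conjugate in $\GL(n,\Z)$.
\item The orbit relation $\RR$ of $\SL(2,\Z)\curvearrowright\T^2$ has
$\Out(\RR)\cong\Z/2$, and
$\Out(L^\infty(\T^2)\rtimes\SL(2,\Z))\cong H^1(\RR,\T)\rtimes\Z/2$.
\end{enumerate}
\end{cor*}

Popa \cite{po1} showed that $L^\infty(\T^2)\rtimes\SL(2,\Z)$ has trivial
fundamental group and that $\Out(\RR)$ is countable. Ozawa \cite{oz} showed
that this factor is solid, and Popa and Vaes \cite{pv} that its Cartan
subalgebra is unique. Part (3) also separates the solid factors attached in
\cite{jo} to the irreducible representations of $\SL(2,\R)$.
The first W$^*$-superrigid groups were found in \cite{ipv}. Later examples
include left-right wreath products \cite{bv}, wreath-like products
\cite{cios} and lattices with property (T) \cite{oa1}. In Theorem A the acting
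group may be free. Its actions are then far from cocycle superrigid, and by
\cite{oa2} its own von Neumann algebra does not even remember its rank.

We deduce Theorem A from a rigidity theorem in ergodic theory. Write
$X=\T^n$, and let a countable group $\Lambda$ act by automorphisms on a
compact metrizable abelian group $Z$. Haar probability measures are denoted
by $\mu$. A \emph{stable orbit equivalence} is a Borel isomorphism
$\theta\colon Z_0\to X_0$ between subsets of positive measure which scales
$\mu$ by a constant and satisfies
$z'\in\Lambda z\Leftrightarrow\theta(z')\in\G\theta(z)$ for $z,z'\in Z_0$.

\begin{thmB}
Let $\G\le\GL(n,\Z)$ be strongly irreducible and proximal. Let
$\Lambda\curvearrowright Z$ be any essentially free ergodic action by
automorphisms of a compact metrizable abelian group, and let
$\theta\colon Z_0\to X_0$ be a stable orbit equivalence with
$\G\curvearrowright X$. Then $\mu(Z_0)=\mu(X_0)$, and there are an affine
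isomorphism $f\colon X\to Z$ and an isomorphism $\pi\colon\G\to\Lambda$
such that $f(\gamma x)=\pi(\gamma)f(x)$, and $\theta^{-1}(x)\in\Lambda f(x)$
for almost every $x\in X_0$.
\end{thmB}

For $\G=\SL(n,\Z)$ with $n\ge3$, results of this kind are due to Furman
\cite{fu1,fu2} and rest on Zimmer's cocycle superrigidity. For free groups,
the closest result we know is Ioana's rigidity theorem for profinite actions
with spectral gap \cite{io}. It compares the orbit cocycle at nearby points,
which stay close because those actions are isometric. In our setting nearby
points separate exponentially fast. We turn this expansion into regularity of
orbit equivalences, with no integrability assumption on the cocycle.

\begin{defn}
Let $\Lambda$ act by measure preserving homeomorphisms on a compact metric
probability space $Y$, and let $\omega\colon\G\times X\to\Lambda$ be a
measurable cocycle. Let $\G$ act on $W=Y\times X$ by
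$\gamma(b,x)=(\omega(\gamma,x)b,\gamma x)$. A \emph{fibred orbit automorphism}
is a measure preserving automorphism $J$ of $W$ that maps orbits onto orbits
and has the form
\[
J(b,x)=(\beta(b,x)b,\ j(b,x))
\]
with measurable $\beta\colon W\to\Lambda$ and $j\colon W\to X$. The action has
\emph{spectral gap} if $L^2_0(W)=L^2(W)\ominus\C$ has no almost invariant
vectors.
\end{defn}

For $x\in X$, let $\bar x\in[-\frac12,\frac12)^n$ be its representative, and
put $|x|=|\bar x|$.

\begin{prop*}
Let $\G$ be strongly irreducible and proximal, assume that
$\G\curvearrowright W$ has spectral gap, and let $J$ be a fibred orbit
automorphism. Then there are compact sets $K\subset W$ of measure arbitrarily
close to $1$, on which $J$ is continuous and injective, and constants $C,r>0$
depending on $K$, with the following property. If $(b,x_0)$, $(b,x_1)$,
$(b,x_2)$ lie in $K$ and $|x_1-x_0|\le|x_2-x_0|\le r$, then
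\[
|j(b,x_1)-j(b,x_0)|\le C\,|j(b,x_2)-j(b,x_0)|.
\]
\end{prop*}

Several ingredients are borrowed. Following nearby points inside a Lusin set
goes back to Ratner \cite{ra}, and obtaining quasi-symmetry by magnification
to Mostow \cite{mo}. Lemma \ref{moves} is modelled on the simultaneous
proximality of \cite{ams}, and Lemma \ref{core} is a bootstrap percolation
argument (cf.\ \cite{bpp}). Step 1 of Section 3 uses Tartar's H-measures
\cite{ta}, together with the map from $\Z^n\setminus\{0\}$ to projective space
that underlies \cite{oz}. The last step of Theorem B uses the measure
classification of Benoist and Quint \cite{bq}. The passage to Theorem A uses
the comultiplication as in \cite{ipv}, and results of \cite{pv,dhi}.

\section{Proof of Proposition}
Fix a proximal element $g\in\G$. After squaring it, we may assume that its top
eigenvalue $\rho$ is positive. There are $e,e^*\in\R^n$ with $|e|=1\le|e^*|$
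such that, as $k\to\infty$,
\begin{equation}\label{prox}
\rho^{-k}g^kv\to\langle e^*,v\rangle e\quad(v\in\R^n),
\qquad \|{\wedge^2}g^k\|=o(\rho^{2k}).
\end{equation}

\begin{lem}\label{gp}
\textup{(i)} For every $\e>0$ there are $\delta>0$ and a finitely supported
probability measure $\nu$ on $\G$ such that
$\nu\{s:|\langle u,sv\rangle|<\delta\}\le\e$ for all unit vectors $u,v$. If
$\G\curvearrowright W$ has spectral gap, we can also arrange that
$\xi\mapsto\sum_s\nu(s)\,\xi\circ s$ has norm at most $1/40$ on $L^2_0(W)$.

\textup{(ii)} For $0<k<n$, the group $\G$ preserves no probability measure on
the Grassmannian of $k$-planes in $\R^n$.
\end{lem}

\begin{proof}
(i) Let $\G^0$ be the identity component of $\G$ in the Zariski topology, and
let $d$ be the dimension of its linear span in $M_n(\R)$. Finitely many proper
subspaces of this span cannot cover $\G^0$. So we can choose inductively
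$s_1,s_2,\ldots\in\G^0$, any $d$ of which are linearly independent. Since
$\G^0$ acts irreducibly, the functional $s\mapsto\langle u,sv\rangle$ is
non-zero on the span, and so vanishes at fewer than $d$ of the $s_i$.

Let $\nu$ be the law of $s_is'$, where $i$ is uniform in
$\{1,\ldots,\lceil d/\e\rceil\}$ and $s'$ is independent of $i$, with any
finitely supported law. Then $\nu\{s:\langle u,sv\rangle=0\}\le\e$ for all unit
vectors $u,v$, and compactness of the sphere gives $\delta$. If there is a
spectral gap, take for the law of $s'$ a high convolution power of a suitable
lazy symmetric measure.

(ii) Suppose that such a measure exists. By (i) and invariance, the planes
$V\subset(e^*)^\perp$ form a null set. For any other $V$, the distance from $e$
to $g^kV$ tends to $0$. By invariance, almost every $V$ contains $e$, and
hence $\G e$. This contradicts irreducibility.
\end{proof}

We say that $A\in\GL(n,\Z)$ \emph{focuses} a non-zero vector $v$ if
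\[
|Av|^2\ge2\|{\wedge^2}A\|\,|v|^2 .
\]
In that case $|Av|\ge\sqrt2|v|$, because $\|{\wedge^2}A\|\ge1$. If $A$ focuses
both $u$ and $v$, then
\begin{equation}\label{angle}
\sin\angle(Au,Av)=\frac{|Au\wedge Av|}{|Au|\,|Av|}\le\frac12\sin\angle(u,v).
\end{equation}

The action on $W$ is essentially free. We work inside an invariant conull Borel
set on which the action is free, $J$ is injective and all defining identities
hold everywhere. For $\psi$ in the full group of the orbit relation, define
$c_1(\psi,w),c_2(\psi,w)\in\G$ by
\[
\psi w=c_1(\psi,w)\,w,\qquad J\psi w=c_2(\psi,w)\,Jw .
\]

\begin{lem}\label{moves}
Let $0<\e<1/200$. There are a random element $\psi$ of the full group, taking
finitely many values, and a Borel set $W_1\subset W$ with
$\mu(W_1)\ge1-2\e$ such that:
\begin{enumerate}
\item[(a)] the operator $P\xi=\mathbb E(\xi\circ\psi)$ has norm at most $1/40$
on $L^2_0(W)$;
\item[(b)] for all $w\in W_1$, $i\in\{1,2\}$ and $v\ne0$, the matrix
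$c_i(\psi,w)$ focuses $v$ with probability at least $9/10$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\nu$ and $\delta$ from Lemma \ref{gp}, with $\e^2$ in place of $\e$. Let
$s_1,s_2,s_3$ be independent with law $\nu$, and put
\[
\psi=\psi''\psi',\qquad \psi'=J^{-1}s_2g^ks_1J,\qquad \psi''=g^ls_3 .
\]
We will choose $k$ first and then $l$. Averaging over $s_3$ gives (a).
For (b), let $|v|=1$.

We have $c_2(\psi,w)=Bs_2g^ks_1$, where $B=c_2(\psi'',\psi'w)$. Suppose that
\begin{equation}\label{good}
|\langle e^*,s_1v\rangle|\ge\delta\quad\text{and}\quad|Bs_2e|\ge\delta\|B\|.
\end{equation}
By \eqref{prox}, as $k\to\infty$ we have
\[
|Bs_2g^ks_1v|\ge(\delta^2-o(1))\rho^k\|B\|,\qquad
\|{\wedge^2}(Bs_2g^ks_1)\|\le o(1)\rho^{2k}\|B\|^2,
\]
uniformly in $B$, $v$, $s_1$ and $s_2$. Fix $k$ so large that \eqref{good}
implies that $c_2(\psi,w)$ focuses $v$. This choice does not depend on $l$.

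The first inequality in \eqref{good} fails with probability at most $\e^2$.
The second does not involve $v$. For each fixed matrix $B$ there is a unit
vector $u$ with $|By|\ge\|B\|\,|\langle u,y\rangle|$ for all $y$, so for fixed
$B$ it also fails with probability at most $\e^2$. If $w$ has law $\mu$, then
$\psi'w$ has law $\mu$ and is independent of $(s_1,s_2,s_3)$, so that $B$ is
independent of $s_2$. Hence the probability that the second inequality fails
has integral at most $\e^2$ over $W$. It is therefore at most $\e$ outside a
set of measure $\e$. This proves (b) for $i=2$ off that set, whatever $l$ is.

Next, $c_1(\psi,w)=g^ls_3A$, where $A=c_1(\psi',w)$. Since $k$ is now fixed,
$A$ ranges over a fixed finite set of matrices for $w$ outside a set of measure
$\e$. Given $s_1$ and $s_2$, we have
$|\langle e^*,s_3Av\rangle|\ge\delta|Av|$ with probability at least $1-\e^2$.
By \eqref{prox}, for $l$ large this inequality implies that $g^ls_3A$
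focuses $v$.
\end{proof}

\begin{lem}\label{core}
Every Borel set $K_0\subset W$ with $\mu(W\setminus K_0)\le1/40$ contains a
Borel set $K_1$ such that $\mu(W\setminus K_1)\le2\mu(W\setminus K_0)$ and
$\mathbb P(\psi w\in K_1)\ge9/10$ for every $w\in K_1$.
\end{lem}

\begin{proof}
Put $U_0=W\setminus K_0$ and $U_{k+1}=U_0\cup\{P1_{U_k}>1/10\}$. These sets
increase. If $\mu(U_k)\le2\mu(U_0)\le1/20$, then by (a),
\[
\mu\{P1_{U_k}>1/10\}\le20^2\,\|P1_{U_k}-\mu(U_k)\|_2^2\le\mu(U_k)/4 .
\]
So $\mu(U_{k+1})\le2\mu(U_0)$. Take $K_1=W\setminus\bigcup_kU_k$.
\end{proof}

We now prove the Proposition. By Lusin's theorem, choose a compact set
$K_0\subset W_1$ with $\mu(K_0)\ge1-3\e$ on which $J$ is continuous, as are the
finitely many discrete-valued functions
\begin{equation}\label{discrete}
\beta(w),\quad c_1(\psi,w),\quad c_2(\psi,w),\quad\omega(c_1(\psi,w),x)
\qquad(w=(b,x)).
\end{equation}
Let $L\ge1$ bound all the norms $\|c_i(\psi,w)^{\pm1}\|$ on $K_0$. Choose
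$0<r_1<1/2$ such that the functions \eqref{discrete} agree at any two points of
$K_0$ at distance at most $r_1$. If two such points $(b,x)$ and $(b,x')$ lie in
the same fibre $\{b\}\times X$, then their images under $J$ lie in a common
fibre. Since $J|_{K_0}$ is a homeomorphism onto its image, for such pairs we
have, uniformly,
\begin{equation}\label{unif}
|x'-x|\to0\iff|j(b,x')-j(b,x)|\to0 .
\end{equation}
Let $K_1$ be given by Lemma \ref{core}, and let $K\subset K_1$ be compact with
$\mu(K)\ge1-7\e$.

To a triple of points $w_i=(b,x_i)\in K_1$, $i=0,1,2$, we attach four vectors
\[
v_i=\overline{x_i-x_0},\qquad v_i'=\overline{j(w_i)-j(w_0)}\qquad(i=1,2).
\]
Call the triple \emph{small} if all four are non-zero and of length at most
$r_1/L$. For a small triple, there is a value of $\psi$ such that
\begin{itemize}
\item $\psi w_0,\psi w_1,\psi w_2\in K_1$;
\item $c_1(\psi,w_0)$ focuses $v_1$ and $v_2$;
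\item $c_2(\psi,w_0)$ focuses $v_1'$ and $v_2'$.
\end{itemize}
Indeed, each of these seven conditions fails with probability at most $1/10$.
The functions \eqref{discrete} agree at $w_0,w_1,w_2$. Hence the triple
$(\psi w_i)_i$ again lies in one fibre, and its four vectors are
$c_1(\psi,w_0)v_i$ and $c_2(\psi,w_0)v_i'$. They have length at most $r_1$.

Repeat this operation as long as the triple is small. The lengths grow by a
factor of at least $\sqrt2$ each time, so the process stops. If
$\|A^{\pm1}\|\le L$ and $u,v$ are unit vectors, then
\[
\bigl|\log|Au|-\log|Av|\bigr|\le\sqrt2L^2\sin\angle(u,v).
\]
By \eqref{angle}, each of the ratios $|v_1|/|v_2|$ and $|v_1'|/|v_2'|$
therefore changes during the whole process by a factor of at most
$C_0=\exp(3L^2)$.

Now let $0<|x_1-x_0|\le|x_2-x_0|\le r$, where $r$ is so small that the triple
is small. For the final triple we have $|v_1|\le C_0|v_2|$. If $v_2$ were very
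short, then by \eqref{unif} all four vectors would be short, and the process
would not have stopped. So $|v_2|$ is bounded below by a positive constant.
By \eqref{unif} again, $|v_2'|\ge r_2$ for a constant $r_2>0$. As
$|v_1'|\le1$, the initial triple satisfies $|v_1'|\le(C_0/r_2)|v_2'|$.
\hspace*{\fill}$\Box$

\section{Proof of Theorem B}
Choose a measurable map $\gamma_0\colon X\to\G$ with $\gamma_0(x)x\in X_0$ and
$\gamma_0=1$ on $X_0$, and put $\sigma(x)=\theta^{-1}(\gamma_0(x)x)$. The
equation $\sigma(\gamma x)=\omega(\gamma,x)\sigma(x)$ defines a cocycle
$\omega\colon\G\times X\to\Lambda$. We will apply the Proposition with $Y=Z$,
so that $W=Z\times X$. By ergodicity, every non-trivial character of $Z$ has an
infinite $\Lambda$-orbit. In particular, finite index subgroups of $\Lambda$
act ergodically. The same is true for $\G\curvearrowright X$.

\step{Step 1. The action on $W$ has spectral gap.}
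We have $L^2_0(W)=L^2_0(X)\oplus L^2(X;L^2_0(Z))$. Almost invariant vectors in
the first summand would give an invariant mean on $\Z^n\setminus\{0\}$ for the
transposed group. This would give an invariant probability measure on
projective space, contrary to Lemma \ref{gp}.

Suppose that $\xi_k$ are almost invariant unit vectors in the second summand.
Thus $\xi_k(\gamma x)-\omega(\gamma,x)\xi_k(x)\to0$ in $L^2$. By the spectral
gap on $X$, the functions $\|\xi_k(\cdot)\|$ tend to $1$ in $L^2$. Choose a
measurable map $\kappa\colon Z\to\Lambda$ with $\kappa(z)z\in Z_0$, and let
$\eta_k(z)$ be the normalization of $\kappa(z)^{-1}\xi_k(\theta(\kappa(z)z))$.
Then $\eta_k(\lambda z)-\lambda\eta_k(z)\to0$ in measure for each
$\lambda\in\Lambda$. So the probability measures
$\chi\mapsto\int|\langle\eta_k(z),\chi\rangle|^2\,dz$ on
$\widehat Z\setminus\{1\}$ cluster at a $\Lambda$-invariant mean
$\mathfrak m$. It vanishes on finite sets.

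The unimodular functions $u_\chi=\chi\circ\sigma$ tend weakly to $0$ in
$L^2(X)$ as $\chi\to\infty$, by the Riemann--Lebesgue lemma. For a continuous
function $h$ on projective space, let $\Op(h)$ be the Fourier multiplier on
$L^2(X)$ with symbol $h([k])$ at $k\ne0$, and $0$ at $k=0$. Then
\[
\Phi(h)=\int\langle\Op(h)u_\chi,u_\chi\rangle\,d\mathfrak m(\chi)
\]
is a state. Since $h([k+k_0])-h([k])\to0$ as $k\to\infty$, the operator
$\Op(h)$ commutes with trigonometric polynomials modulo compact operators.
Let $E,F\subset X$ be Borel. Approximating $1_E$ in $L^2$ by trigonometric
polynomials, we see that as $\chi\to\infty$, uniformly in $\chi'$,
\begin{equation}\label{hm}
\langle\Op(h)(1_Eu_\chi),1_Fu_{\chi'}\rangle
-\langle\Op(h)u_\chi,1_{E\cap F}u_{\chi'}\rangle\to0 .
\end{equation}

Fix $\gamma\in\G$ and put $X_\lambda=\{x:\omega(\gamma,x)=\lambda\}$. Then
$u_\chi\circ\gamma=\sum_\lambda1_{X_\lambda}u_{\chi\circ\lambda}$, and the
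series converges in $L^2$ uniformly in $\chi$. Using \eqref{hm} and then the
invariance of $\mathfrak m$, we get
\begin{align*}
\Phi(h\circ\gamma^T)
&=\int\langle\Op(h)(u_\chi\circ\gamma),u_\chi\circ\gamma\rangle\,d\mathfrak m(\chi)\\
&=\lim_S\sum_{\lambda\in S}\int
\langle\Op(h)u_{\chi\circ\lambda},1_{X_\lambda}u_{\chi\circ\lambda}\rangle
\,d\mathfrak m(\chi)=\Phi(h),
\end{align*}
where $S$ runs over the finite subsets of $\Lambda$. This again contradicts
Lemma \ref{gp}.

\step{Step 2. Translations of $Z$ are differentiable in the coordinates of $X$.}
For $b\in Z$, put $T_b(x)=\theta(\theta^{-1}(x)+b)$ wherever this is defined.
The map $T_b$ is injective and measure preserving. Let $W_0$ be the set of
$(b,x)$ for which $T_b(x)$ is defined, and put $J_0(b,x)=(b,T_b(x))$.

The map $(b,x)\mapsto(b,\theta^{-1}(x))$ identifies the orbit relation of $W$,
restricted to $Z\times X_0$, with a restriction of the orbit relation of the
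diagonal action of $\Lambda$ on $Z\times Z$. The shear $(b,z)\mapsto(b,z+b)$
commutes with the diagonal action. Hence $J_0$ is a measure preserving
isomorphism between two restrictions of the orbit relation of $W$. This
relation is ergodic by Step 1. So $J_0$ extends to a measure preserving orbit
automorphism $J$ of $W$, which is piecewise of the form $\gamma'J_0\gamma$.
In particular, $J$ is fibred.

Take $K,C,r$ from the Proposition, and replace $K$ by a compact subset of
$K\cap W_0$ of almost the same measure on which $J=J_0$. Put
$K_b=\{x:(b,x)\in K\}$. Let $x\in K_b$ be such that $T_bx$ is a density point
of $T_b(K_b)$. For $x_1\in K_b$ close to $x$, put $R=|T_bx_1-T_bx|/C$. Every
$x_2\in K_b$ with $|T_bx_2-T_bx|<R$ lies within $r$ of $x$, because
$T_b|_{K_b}$ has a continuous inverse. By the Proposition, it then satisfies
$|x_2-x|<|x_1-x|$. Comparing volumes gives $R\le(1+o(1))|x_1-x|$ as
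$x_1\to x$. After shrinking $K$ slightly and decreasing $r$, we thus have
\begin{equation}\label{lip}
|T_bx_1-T_bx|\le2C|x_1-x|\qquad(x,x_1\in K_b,\ |x_1-x|\le r).
\end{equation}

By Rademacher's theorem, $T_b|_{K_b}$ is differentiable along $K_b$ at almost
every point. At density points the derivative is unique. It is therefore
independent of $K$ and measurable in $(b,x)$. Its determinant is $\pm1$ almost
everywhere, by the area formula.

We pass to the coordinates $(z,z')=(\theta^{-1}(x),\theta^{-1}(x)+b)$, which
identify $W_0$ with $Z_0^2$. Write $D(z',z)\in\GL(n,\R)$ for the derivative of
$T_b$ at $x$. The chain rule for $T_{b'}T_b=T_{b+b'}$ gives
$D(z'',z')D(z',z)=D(z'',z)$ for almost all triples. Fixing a generic $z''$, we
obtain a measurable map $\phi\colon Z_0\to\GL(n,\R)$ with
$D(z',z)=\phi(z')^{-1}\phi(z)$ almost everywhere.

For $a\in Z$ and $z,z+a\in Z_0$, put
\[
d_a(z)=\overline{\theta(z+a)-\theta(z)}\in\R^n .
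\]
This vector is non-zero if $a\ne0$. As $a\to0$, the domain of $d_a$ tends to
$Z_0$ in measure, and $d_a\to0$ in measure. Let $\KK\subset Z_0^2$ be a compact
subset of the image of $K$ on which $(z,z')\mapsto\theta(z)$ is continuous. We
can make $\mu(Z_0^2\setminus\KK)$ as small as we like. By \eqref{lip}, for all
$a$ near $0$,
\begin{equation}\label{lip2}
|d_a(z')|\le2C|d_a(z)|\quad\text{if }(z,z'),(z+a,z'+a)\in\KK .
\end{equation}
Moreover, for almost every $(z,z')\in\KK$, we have
$d_a(z')=D(z',z)d_a(z)+o(|d_a(z)|)$ as $a\to0$ subject to
$(z+a,z'+a)\in\KK$. Translation is continuous in measure, so it follows that
\[
\frac{|\phi(z')d_a(z')-\phi(z)d_a(z)|}{|\phi(z)d_a(z)|}\to0
\quad\text{in measure on $Z_0^2$ as }0\ne a\to0 .
\]
By Fubini's theorem we can fix a suitable $z$ for each $a\neq0$ near $0$. This
gives non-zero vectors $\ell(a)\in\R^n$ with
\begin{equation}\label{ell}
\frac{|\phi(z)d_a(z)-\ell(a)|}{|\ell(a)|}\to0
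\quad\text{in measure on $Z_0$ as }0\ne a\to0 .
\end{equation}
Put $\ell(0)=0$. Note that $\ell(a)\to0$ as $a\to0$.

\step{Step 3. The group $Z$ is a torus of dimension at most $n$.}
We have $d_{a+a'}(z)=d_a(z+a')+d_{a'}(z)$ whenever the two vectors on the right
are defined and short. Also $\phi(z)\phi(z+a')^{-1}\to1$ in measure as
$a'\to0$. Evaluating at a typical point $z$ and using \eqref{ell}, we find
\begin{equation}\label{add}
\ell(a+a')=\ell(a)+\ell(a')+o(|\ell(a)|+|\ell(a')|)\qquad(a,a'\to0).
\end{equation}
So there is a neighbourhood of $0$ on which $\ell$ is bounded and
$|\ell(2a)|\ge\frac32|\ell(a)|$. It contains no non-trivial subgroup. Every
neighbourhood of $0$ contains the annihilator of a finitely generated subgroup
of $\widehat Z$, so $\widehat Z$ is finitely generated. The identity component
of $Z$ is then an invariant set of positive measure, and hence equals $Z$.
Thus $Z=\T^m$ for some $m\ge1$, and $\Lambda\le\GL(m,\Z)$.

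Let $\eta>0$. On a small ball around $0$ we have
$|\ell(2a)|\le2^{1+\eta}|\ell(a)|$ and
$|\ell(a+a')|\le2|\ell(a)|+2|\ell(a')|$. The second inequality shows that
$|\ell|$ is bounded below on every small closed annulus. Indeed, if $a_k\to a$
and $\ell(a_k)\to0$, then $\ell(a)=0$. The first inequality now gives
$|\ell(a)|\ge c|a|^{1+\eta}$ near $0$, for some $c>0$.

Choose $\KK$ with $\mu(\KK)>0.9\,\mu(Z_0)^2$. The set $Z_1$ of those $z$ whose
slice $\{z':(z,z')\in\KK\}$ has measure more than $0.9\,\mu(Z_0)$ is not null.
Let $z,z+a\in Z_1$ with $a$ small. The points $z'$ for which both $(z,z')$ and
$(z+a,z'+a)$ lie in $\KK$ form a set of measure at least $\mu(Z_0)/2$. By
\eqref{ell}, one of them satisfies $|d_a(z')|\ge c'|\ell(a)|$, where $c'>0$
depends only on $\phi$. So \eqref{lip2} gives
\[
|\theta(z+a)-\theta(z)|\ge c''|a|^{1+\eta}
\]
for a constant $c''>0$. Thus a subset of $\T^m$ of positive measure is the
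image of a subset of $\T^n$ under a H\"older map of exponent $1/(1+\eta)$.
Comparing Hausdorff dimensions gives $m\le(1+\eta)n$. Hence $m\le n$.

\step{Step 4. We have $m=n$, and there is a measurable map
$E\colon Z_0\to\GL(n,\R)$ such that, almost everywhere,}
\begin{equation}\label{cocycle}
E(\lambda z)\lambda=\gamma E(z)\quad\text{whenever}\quad
\theta(\lambda z)=\gamma\theta(z).
\end{equation}
Let $e_1,\ldots,e_m$ be the standard basis of $\Z^m$, and put
$N_k=\max_i|\ell(2^{-k}e_i)|$. Pass to a subsequence along which each
$\ell(2^{-k}e_i)/N_k$ converges. By \eqref{add}, there is a non-zero linear map
$\ell_\infty\colon\R^m\to\R^n$ with $\ell(2^{-k}u)/N_k\to\ell_\infty u$ for
every $u\in\Z^m$. Put $E(z)=\phi(z)^{-1}\ell_\infty$. By \eqref{ell},
$d_{2^{-k}u}(z)/N_k\to E(z)u$ in measure.

Fix $\lambda$ and $\gamma$. If both $z$ and $z+a$ lie in the set where
$\theta\lambda=\gamma\theta$, and $d_a(z)$ is short, then
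$d_{\lambda a}(\lambda z)=\gamma d_a(z)$. Taking $a=2^{-k}u$ and passing to the
limit gives \eqref{cocycle}.

By \eqref{cocycle}, the map $\theta(z)\mapsto E(z)\R^m$ extends to a
$\G$-equivariant map from $X$ to a Grassmannian. Lemma \ref{gp} forces $E(z)$
to be onto. Since $m\le n$, it is invertible.

\step{Step 5. The map $\theta^{-1}$ is affine on a set of positive measure.}
We use the following case of \cite[Theorem 1.1]{bq}. Let $\mathsf G$ be a real
Lie group, $\mathsf L$ a lattice and $\G_0\le\mathsf G$ a finitely generated
subgroup. Assume that the Zariski closure of $\mathrm{Ad}\,\G_0$ is Zariski
connected and semisimple with no compact factor. Then every $\G_0$-invariant
ergodic probability measure on $\mathsf G/\mathsf L$ is supported on a single
closed orbit of its stabilizer.

Let $\mathbf H$ be the identity component of the Zariski closure of $\G$, and
replace $g$ by a power lying in $\mathbf H$. The group $\mathbf H$ acts
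irreducibly, so it is reductive. Its centre preserves the line $\R e$, so it
consists of scalars, and is finite. Thus $\mathbf H$ is semisimple. A connected
compact factor commutes with the hyperbolic part of $g$, so it fixes $e$, and
is trivial by irreducibility. By \cite[Theorem 3]{ti}, $\G\cap\mathbf H$
contains a finitely generated subgroup $\G_0$ that is Zariski dense in
$\mathbf H$. Its finite index subgroups act irreducibly on $\R^n$ and
ergodically on $X$.

Let $\mathcal Y=(\R^n\rtimes\SL(n,\R))/(\Z^n\rtimes\SL(n,\Z))$ be the space of
translates of unimodular lattices in $\R^n$. It contains $X$ as the set of
translates of $\Z^n$. By \eqref{cocycle} and ergodicity, $|\det E|$ is
constant, and we rescale $E$ to make it $1$. By \eqref{cocycle} again,
\[
F(\theta(z))=E(z)(\bar z+\Z^n)
\]
extends to a $\G$-equivariant map $F\colon X\to\mathcal Y$. The law of
$(x,F(x))$ on $\mathcal Y\times\mathcal Y$ is invariant and ergodic under every
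finite index subgroup of $\G_0$, acting diagonally. By the theorem just quoted,
it lives on one orbit of its stabilizer $H$. The identity component $H^0$ has
finitely many orbits there, and $\G_0$ permutes them. So $H^0$ is transitive.

The first projection of $H^0$ is connected and acts transitively on $X$, so it
is the translation group $\R^n$. If $(1,h)\in H$, then $h$ fixes $F(x)$ for
almost every $x$. As stabilizers in $\mathcal Y$ are discrete, such elements
contain no non-trivial one-parameter subgroup. The Lie algebra of $H$ is
therefore the graph of a $\G_0$-equivariant Lie algebra homomorphism
\[
\R^n\ni v\mapsto(Bv,\alpha(v))\in\R^n\rtimes\mathfrak{sl}(n,\R).
\]
The matrices $\alpha(v)$ commute. Their joint eigenvalues are finitely many
linear functions of $v$, which $\G_0$ permutes. By strong irreducibility these
functions vanish, so the $\alpha(v)$ are nilpotent. Their common kernel is
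non-zero and $\G_0$-invariant, whence $\alpha=0$.

Thus for each $v\in\R^n$ we have $F(x+v)=F(x)+Bv$ for almost every $x$. It
follows that the lattice $E(z)\Z^n$ is essentially constant, and that $F$
agrees almost everywhere with an affine map from $X$ to the quotient of $\R^n$
by this lattice. In particular, $E$ takes countably many values. Let $E=E_0$ on
a set $Z_2\subset Z_0$ of positive measure, and put
\[
f(x)=E_0^{-1}F(x)\in\R^n/\Z^n=Z,\qquad\pi(\gamma)=E_0^{-1}\gamma E_0 .
\]
Then $f$ is affine, $\pi(\G)\le\GL(n,\Z)$, $f(\gamma x)=\pi(\gamma)f(x)$, and
$f=\theta^{-1}$ almost everywhere on $X_2=\theta(Z_2)$.

\step{Step 6. Conclusion.}
The elements $\gamma$ with $\mu(X_2\cap\gamma X_2)>0$ generate $\G$. Indeed,
let $\G_1$ be the group they generate. The translates $\gamma\G_1X_2$, for
$\gamma\in\G/\G_1$, are essentially disjoint. So $\G_1$ has finite index, hence
is ergodic, and hence equals $\G$. In the same way, the elements $\lambda$ with
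$\mu(Z_2\cap\lambda Z_2)>0$ generate $\Lambda$. By \eqref{cocycle}, $\pi$ maps
the first generating set onto the second. So $\pi(\G)=\Lambda$.

By equivariance, $f(x)\in\Lambda\sigma(x)$ for almost every $x\in X$. If $y$ is
in the kernel of the linear part of $f$, then
$\sigma(x+y)\in\Lambda\sigma(x)$, and so $x+y\in\G x$, for almost every $x$.
Thus $(\gamma-1)x=y$ on a set of positive measure for some $\gamma$, which
forces $\gamma=1$ and $y=0$. Hence $f$ is an affine isomorphism. It preserves
$\mu$ and agrees with $\theta^{-1}$ on $X_2$, so $\mu(Z_0)=\mu(X_0)$.
\hspace*{\fill}$\Box$

\section{Proof of Theorem A}
Write $N=\LL(G)=(L^\infty(X)\rtimes\G)^t$, where $\G$ acts on
$X=\widehat{\Z^n}$. Let $A\subset N$ be the Cartan subalgebra obtained by
amplifying $L^\infty(X)$. The group $\G$ is non-amenable by Lemma \ref{gp}, so
$G$ is non-amenable and has infinite conjugacy classes. Let $v_h$, $h\in G$, be
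the canonical unitaries, and let $\Delta\colon N\to N\vt N$ be given by
$\Delta(v_h)=v_h\otimes v_h$. Then $\Delta(N)'\cap(N\vt N)=\C$.

We will find a normal abelian subgroup $\Sigma$ of $G$ such that $\LL(\Sigma)$
is unitarily conjugate to $A$. We write $P\prec Q$ for Popa's intertwining
relation \cite{po2}, and $(Q)_1$ for the unit ball of $Q$. We use the following
known results.
\begin{enumerate}
\item[(I)] \cite[Theorem 1.4]{pv} Let the weakly amenable bi-exact group $\G$
act on a tracial von Neumann algebra $B$, preserving the trace. If $P$ is an
amenable subalgebra of a corner of $B\rtimes\G$, then $P\prec B$ or the
normalizer of $P$ generates an algebra that is amenable relative to $B$.
\item[(II)] \cite[Theorem 4.1]{dhi} If $P,Q\subset N$ and
$\Delta(P)\prec N\vt Q$, there is a decreasing sequence of subgroups
$H_k\le G$ with $P\prec\LL(H_k)$ for all $k$, and
$Q'\cap N\prec\LL(\bigcup_kC_G(H_k))$.
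\item[(III)] \cite[Lemma 3.5]{va} If $P\prec Q$ in $N$, then
$Q'\cap N\prec P'\cap N$.
\item[(IV)] \cite{ka} If $\LL(H)$ has a non-zero type I summand, then the
FC-centre of $H$ has finite index in $H$ and has finite commutator subgroup.
This applies in particular when $\LL(H)\prec A$.
\end{enumerate}

The algebra $\Delta(N)$ is not amenable relative to $N\vt A$. Otherwise, since
$A$ is amenable, there would be a $\Delta(N)$-central state on
$N\vt\mathbb B(\ell_2G)$, and its restriction to $1\otimes\ell_\infty(G)$ would
be an invariant mean. We view $N\vt N$ as a corner of a crossed product by
$\G$, through the second tensor factor. Then (I) gives
\begin{equation}\label{delta}
\Delta(A)\prec N\vt A .
\end{equation}

Let $Q$ be a regular subalgebra of a tracial von Neumann algebra $P$. Call a
bounded subset of $P$ \emph{tight over} $Q$ if for every $\e>0$ it lies within
$\|\cdot\|_2$-distance $\e$ of $\sum_{i\le k}w_i(Q)_1$, for some
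$w_1,\ldots,w_k\in P$. Tightness is preserved by sums and by left
multiplication by a fixed element. By regularity, it is also preserved by right
multiplication by a fixed element. Call $T\subset G$ \emph{tight} if
$\{v_h:h\in T\}$ is tight over $A$. Left and right translates of tight sets are
tight. Call a subgroup $H\le G$ \emph{large} if every tight set meets only
finitely many left cosets of $H$. Large subgroups are closed under conjugation,
finite intersections, passing to overgroups and passing to finite index
subgroups.

\begin{lem}\label{large}
A subgroup $H\le G$ is large if and only if $A\prec\LL(H)$.
\end{lem}

\begin{proof}
We first find a tight set $T$ that carries at least half of the Fourier mass of
every unitary of $A$. Consider the elements $y\in N\vt N$ for which
$\Delta((A)_1)y$ is tight over $N\vt A$. They form a $\|\cdot\|_2$-closed right
ideal $p(N\vt N)$, where $p$ is a projection. The ideal is non-zero by
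\eqref{delta}. It is invariant under left multiplication by $\Delta(w)$ for
every unitary $w$ normalizing $A$. So $p$ commutes with $\Delta(N)$, and $p=1$.

Let $(w_i)$ be an orthonormal basis of $N$ over $A$ consisting of normalizing
partial isometries, and put $q_k(x)=\sum_{i\le k}w_iE_A(w_i^*x)$. The
projections $1\otimes q_k$ are right $N\vt A$-linear and increase to $1$. They
therefore converge uniformly on the tight set $\Delta((A)_1)$. So we can choose
$k_1<k_2<\cdots$ such that, for all $a=\sum_ha_hv_h\in(A)_1$ and $i\ge1$,
\[
\sum_h|a_h|^2\,\|v_h-q_{k_i}(v_h)\|_2^2\le\tfrac12\,8^{-i}.
\]
The set $T=\{h:\|v_h-q_{k_i}(v_h)\|_2\le2^{-i}\text{ for all }i\ge1\}$ is
tight, and $\sum_{h\notin T}|a_h|^2\le1/2$.

If $H$ is large, then $T\subset SH$ for a finite set $S$. So
$\sum_{s\in S}\|E_{\LL(H)}(v_s^*u)\|_2^2\ge1/2$ for every unitary $u\in A$, and
$A\prec\LL(H)$.

Conversely, let $A\prec\LL(H)$. There is a non-zero $y=\sum_hy_hv_h\in N$ with
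$(A)_1y\subset y(\LL(H))_1$. Fix $h_0$ with $y_{h_0}\ne0$, and let $T'$ be a
tight set. For $h\in T'$, the element $v_hh_0^{-1}:=v_{hh_0^{-1}}$ runs over a
set that is tight over $A$. Hence the elements $v_{hh_0^{-1}}y$ are uniformly
approximated by sets of the form $\sum_{i\le k}x_iy(\LL(H))_1$ with $x_i\in N$.
So there is a finite set $S\subset G$ such that each of them is at distance
less than $|y_{h_0}|$ from $\ell_2(SH)$. The Fourier coefficient of
$v_{hh_0^{-1}}y$ at $h$ is $y_{h_0}$. Thus $T'\subset SH$, and $H$ is large.
\end{proof}

The set $G_0=\{h\in G:C_G(h)\text{ is large}\}$ is a normal subgroup of $G$.
Apply (II) to \eqref{delta}. By Lemma \ref{large} the groups $H_k$ are large,
so their centralizers lie in $G_0$. As $A'\cap N=A$, we get $A\prec\LL(G_0)$.
So $G_0$ is large.

Let $G_1\le G_0$ be finitely generated. Then $C_G(G_1)$ is large, so
$A\prec\LL(C_G(G_1))$. By (III), $\LL(G_1)\prec A$, and by (IV), $G_1$ is
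amenable. Thus $\LL(G_0)$ is amenable. It is regular in the non-amenable factor
$N$, so (I) gives $\LL(G_0)\prec A$.

Let $\Sigma$ be the FC-centre of $G_0$, which is normal in $G$. By (IV), it has
finite index in $G_0$, so it is large. Also by (IV), its commutator subgroup is
a finite normal subgroup of $G$, and hence is trivial. Suppose that $h\in G$
has only finitely many conjugates under $\Sigma$. Then $C_G(h)$ is large, so
$h\in G_0$. Its conjugacy class in $G_0$ is finite, so $h\in\Sigma$. Therefore
$\LL(\Sigma)$ is a Cartan subalgebra of $N$, and $\Lambda=G/\Sigma$ acts
essentially freely and ergodically on $Z=\widehat\Sigma$.

Since $\LL(\Sigma)\prec A$, the two Cartan subalgebras are unitarily conjugate
\cite[Theorem A.1]{po1}. By \cite{fm}, there is a stable orbit equivalence
$\theta\colon Z_0\to X_0$ with $\mu(X_0)=t\mu(Z_0)$. Theorem B gives $t=1$.
The linear part of $f$ is an isomorphism $X\cong Z$ that is equivariant for
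$\pi\colon\G\cong G/\Sigma$. Its dual identifies $\Sigma$ with the $\G$-module
$\Z^n$, which gives the exact sequence. If $\G$ is free, the sequence splits.
\hspace*{\fill}$\Box$

\section{Proof of Corollary}
Part (1) is a special case of Theorem A. The factors in (3) and (4) have a
unique Cartan subalgebra up to unitary conjugacy \cite{pv}. So a stable
isomorphism in (3) gives a stable orbit equivalence, and Theorem B applies.
The converse implication in (3) is clear.

Now let $\G=\SL(2,\Z)$. By Theorem B, every automorphism of $\RR$ agrees,
modulo the full group, with an affine automorphism of $\T^2$ that normalizes
$\G$. The translation part of such a map is fixed by $\G$, so it is zero. An
element of $\GL(2,\Z)$ belongs to the full group only if it lies in $\G$. Hence
$\Out(\RR)=\GL(2,\Z)/\G\cong\Z/2$. The formula for the factor follows from
\cite{fm}. This proves (4).

For (2), write $\G=C_4*_{C_2}C_6$, where $C_k$ is cyclic of order $k$, and put
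$V=\Z^2$. A generator $s$ of $C_k$ fixes no non-zero vector. So
$H^2(C_k,V)=0$ and $H^1(C_k,V)=V/(s-1)V$. The latter group has order $4$, $2$,
$1$ for $k=2$, $4$, $6$ respectively. The restriction map
$H^1(C_4,V)\to H^1(C_2,V)$ is injective, because $V^{C_2}=0$. The
Mayer--Vietoris sequence now gives $H^2(\G,V)\cong\Z/2$. By Theorem A, there
are at most two groups with the given von Neumann algebra.

Let $G'$ be the non-split extension. Then $\LL(G')$ is the crossed product of
$L^\infty(\T^2)$ by $\G$, twisted by a $2$-cocycle with values in the unitary
group $U$ of $L^\infty(\T^2)$. Each $C_k$ acts essentially freely on $\T^2$, so
$U$ is a coinduced $C_k$-module, and $H^i(C_k,U)=0$ for $i\ge1$. By
Mayer--Vietoris, $H^2(\G,U)=0$. Hence $\LL(G')\cong L^\infty(\T^2)\rtimes\G$.

It remains to see that the two extensions are not isomorphic as groups. In
either one, an abelian normal subgroup maps into $\{\pm1\}\subset\G$. It cannot
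contain a lift of $-1$, for it would then contain $2V$, which does not commute
with that lift. So $V$ is the largest abelian normal subgroup, and an
isomorphism between the two groups would split $G'$.
\hspace*{\fill}$\Box$

\end{document}
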